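\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Fb}{\bar F}
\newcommand{\vp}{\varphi}

\title[Last passage percolation with regularly varying weights]{Last Passage Percolation with Regularly Varying Weights: Hidden Weights, Limit Shape and Fluctuation Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 60G70, 82B44}
\keywords{last passage percolation, regular variation, limit shape, strict concavity, fluctuation exponents}

\begin{document}

\begin{abstract}
We study directed last passage percolation on $\Z^2$ with iid non-negative weights whose tail is regularly varying with index $-\alpha$. Truncating the weights hides part of the time constant, and we bound this part from both sides in terms of the local curvature of the limit shape. We apply the bounds to the shape and to the fluctuations. The shape function is strictly concave for $2<\alpha<4$ and continuously differentiable for $2<\alpha<3$. For $2<\alpha<7/2$, passage times and geodesics fluctuate with the conjectured exponents $3/(2\alpha-1)$ and $(\alpha+1)/(2\alpha-1)$ along suitable endpoints, which exist in a dense set of directions. No curvature hypothesis is needed for this.
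\end{abstract}
\maketitle

\section{Introduction}

This paper uses the largest weights in planar last passage percolation to establish regularity of the limit shape and to find the order of the fluctuations.

The passage time to a distant point of $\Z^2$ grows linearly, at a rate given by a concave function $g$ of the direction \cite{Martin}. For exponential and geometric weights $g$ is explicit \cite{Rost,Johansson}. For other continuous laws, strict concavity and differentiability of $g$ are long-standing conjectures. Properties of this kind are standing hypotheses in much of the work on geodesics and exponents; see, for instance, \cite{NP,GRS,ADH}. Related positive results concern the ends of the flat pieces created by a large atom \cite{DL,AD}, non-polygonal shapes for specially constructed laws \cite{DH}, and models in continuous space \cite{BD}. To our knowledge, neither property has been proved across all directions for lattice last passage percolation with a non-solvable iid law.

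A second open problem concerns weights with a tail of index $-\alpha$. For $\alpha<2$ the scaling limit was found in \cite{HM}. Heavy tailed polymers are treated in \cite{AL,DZ,BT} and the boundary case $\alpha=2$ in \cite{GGN}. For $2<\alpha<5$, a Flory argument \cite{Zhang,Krug,BBP,GLBR} predicts that at distance $n$ the passage time fluctuates by $n^\chi$ and the geodesic by $n^\xi$, where
\begin{equation}\label{eq:flory}
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{\alpha+1}{2\alpha-1}.
\end{equation}
We know of no proof of \eqref{eq:flory} for any $\alpha$ in this range.

We have three goals.
\begin{enumerate}
\item We estimate how much of $g$ is lost when the weights are truncated at a high level. Section \ref{sec:setup} sets up the truncation and Section \ref{sec:hidden} gives the estimates.
\item In Section \ref{sec:shape} we settle the shape problem for a class of laws that includes Pareto laws.
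\begin{enumerate}
\item If $2<\alpha<4$, then $g$ is strictly concave (Theorem \ref{thm:concave}).
\item If $2<\alpha<3$, then $g$ is continuously differentiable and its curvature measure is locally doubling (Theorem \ref{thm:smooth}).
\end{enumerate}
\item In Section \ref{sec:exp} we prove \eqref{eq:flory} for $2<\alpha<7/2$, with bounds that match up to constants, in every direction where $g$ has finite non-zero curvature. We also prove it with no assumption on $g$, along sequences of endpoints whose limiting directions are dense. For $2<\alpha<3$ these endpoints can be taken along a fixed ray.
\end{enumerate}

Our use of big weights has a parallel in the treatment of hidden regular variation by Lindskog, Resnick and Roy \cite{LRR}. They separate the big jumps visible at one scale from the remainder, show that $j$ such jumps cost the $j$th power of the tail, and obtain a hierarchy of regimes by deleting what is visible and rescaling. Like them, we separate big values from the remainder, here at all truncation levels at once. Summing a similar $j$-jump bound over $j$ limits what the hidden weights can contribute. Comparing one big weight with two shows that they must contribute wherever the shape is flat. The new point is that the truncated shape is still concave, and that at the end of a flat piece or at a corner these three facts are incompatible. The effect resembles the rounding of phase transitions by disorder \cite{AW}. Our other tools are the entropy method \cite{BLM} and a version of Alexander's approximation of subadditive functions \cite{Alexander}, which we must run without the usual logarithmic loss.

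\section{Passage times, truncation and curvature}\label{sec:setup}

Write sites of $\Z^2$ as $(t,y)$ and let paths take steps $(1,0)$ and $(1,1)$. This is the usual up-right model in other coordinates. Let $\V=\{(t,y)\in\mathbb R^2:0\le y\le t\}$, and for $v=(t,y)\in\V\setminus\{0\}$ put $|v|=t$ and $\theta_v=y/t$. We identify a function $f$ on $[0,1]$ with its extension $f(v)=|v|f(\theta_v)$, so affine functions of $\theta$ are linear functions of $v$.

The weights $\omega_z$, $z\in\Z^2$, are iid copies of $\omega\ge0$, and $\Fb(x)=P[\omega>x]$. For $v-u\in\V$, let $T(u,v)$ be the largest total weight of a path from $u$ to $v$, not counting $\omega_u$. A maximizing path is a geodesic, and $T(v)=T(0,v)$. By \cite{Martin}, if $\int_0^\infty\Fb^{1/2}<\infty$, there is a continuous concave function $g$ on $[0,1]$ such that, for an absolute constant $C$,
\begin{equation}\label{eq:martin}
ET(v)\le g(v)\le C|v|\int_0^\infty\Fb(x)^{1/2}dx,\qquad
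E\max_{|v|=n}|T(v)-g(v)|=o(n).
\end{equation}
The uniformity here follows from $L_1$ convergence in finitely many directions, continuity of $g$ and monotonicity of $T$. Also $g(\theta)=g(1-\theta)$, and $ET(v)=g(v)$ when $\theta_v\in\{0,1\}$. We call $\mu=-g''$, a locally finite measure on $(0,1)$, the curvature measure.

\subsection{Soft truncation.}
For $\lambda\ge0$ set $\omega^\lambda=\omega/(1+\lambda\omega)$. Let $T^\lambda$ and $g^\lambda$ be the passage time and shape function for these weights. We have
\begin{equation}\label{eq:soft}
\omega^\lambda\le1/\lambda,\qquad \partial_\lambda\omega^\lambda=-(\omega^\lambda)^2,\qquad
\lambda(\omega^\lambda)^2\le\omega-\omega^\lambda\le\min(\omega,\lambda\omega^2).
\end{equation}
Since $\omega^\lambda$ is convex and decreasing in $\lambda$, so is $g^\lambda(\theta)$. Hence
\begin{equation}\label{eq:convex}
0\le g^\lambda-g^{\lambda+s}\le(s/\lambda)(g-g^\lambda),\qquad \lambda,s>0.
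\end{equation}

\begin{prop}\label{prop:conc}
Let $Z^\lambda=\max_\Gamma\bigl(c_\Gamma+\sum_{z\in\Gamma}\omega_z^\lambda\bigr)$, where $\Gamma$ ranges over finitely many finite sets of sites and the $c_\Gamma$ are constants. Assume $E\omega<\infty$.

(i) For $\lambda\ge0$ and $s>0$, $\log E\exp(sZ^{\lambda+s/2})\le sEZ^\lambda$.

(ii) For $\lambda>0$, $\operatorname{Var}Z^\lambda\le\lambda^{-1}E(Z^0-Z^\lambda)$.
\end{prop}

\subsection{The width of a concave function.}
For a continuous concave $f$ on $[0,1]$ and $\kappa>0$, define
\begin{align*}
\Delta_f(\theta,h)&=2f(\theta)-f(\theta-h)-f(\theta+h),\\
h_f(\theta,\kappa)&=\max\{h\le\theta\wedge(1-\theta):\Delta_f(\theta,h)\le\kappa\}.
\end{align*}
Thus $f$ is flat to precision $\kappa$ within distance $h_f(\theta,\kappa)$ of $\theta$.

\begin{lem}\label{lem:width}
(i) $h_f(\theta,\kappa)\le h_f(\theta,a\kappa)\le ah_f(\theta,\kappa)$ for $a\ge1$.

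(ii) $h_f(\theta',\kappa)\le h_f(\theta,\kappa)+|\theta'-\theta|$.

(iii) Let $0<\theta<1$ and $h=h_f(\theta,\kappa)$. There is an affine $\Lambda$ with $\Lambda(\theta)=f(\theta)$, whose slope is within $\kappa/(4h)$ of that of a supporting line at $\theta$, such that for $u=(t,y)\in\V$,
\begin{gather}
f(u)\le\Lambda(u)+\frac{\kappa t}2-\frac{\kappa}{4h}|y-t\theta|,\label{eq:tent}\\
f(u)\ge\Lambda(u)-2\kappa t\quad\text{if }|y-t\theta|\le th.\label{eq:flat}
\end{gather}
\end{lem}

\subsection{Proofs}
\subsubsection{Proof of Proposition \ref{prop:conc}.}
Let $\lambda>0$ and let $\Gamma$ be a maximizer. Replacing $\omega_z$ by $0$ lowers $Z^\lambda$ by at most $\omega^\lambda_z1_{[z\in\Gamma]}$. Put $\Sigma^\lambda=\sum_{z\in\Gamma}(\omega_z^\lambda)^2$. The Efron--Stein inequality and the modified logarithmic Sobolev inequality \cite[Theorems 3.1 and 6.6]{BLM} then give
\[
\operatorname{Var}Z^\lambda\le E\Sigma^\lambda,\qquad
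\operatorname{Ent}(e^{sZ^\lambda})\le\tfrac12s^2E[e^{sZ^\lambda}\Sigma^\lambda],
\]
where $\operatorname{Ent}X=E[X\log X]-EX\log EX$. By \eqref{eq:soft}, $\lambda\Sigma^\lambda\le Z^0-Z^\lambda$, which proves (ii).

For (i) we follow Herbst's argument while moving the truncation. The function $Z_s=Z^{\lambda+s/2}$ is Lipschitz in $s$, with derivative $-\frac12\Sigma^{\lambda+s/2}$ almost everywhere. So for almost every $s$,
\[
\frac{d}{ds}\Bigl(\frac1s\log Ee^{sZ_s}\Bigr)
=\frac{\operatorname{Ent}(e^{sZ_s})-\frac12s^2E[e^{sZ_s}\Sigma^{\lambda+s/2}]}{s^2Ee^{sZ_s}}\le0.
\]
The function being differentiated tends to $EZ^\lambda$ as $s\downarrow0$. This proves (i) for $\lambda>0$, and monotone convergence covers $\lambda=0$. \qed

\subsubsection{Proof of Lemma \ref{lem:width}.}
With $\nu=-f''$ we have $\Delta_f(\theta,h)=\int(h-|x-\theta|)^+\nu(dx)$. This is convex in $h$ and vanishes at $0$, which gives (i). It also shows $\Delta_f(\theta,h-|\theta'-\theta|)\le\Delta_f(\theta',h)$, which gives (ii).

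For (iii), let $L$ be a supporting line at $\theta$. Then $0\le L-f\le\kappa$ on $[\theta-h,\theta+h]$. At one end of this interval, say the right end, either $L-f\ge\kappa/2$ or the boundary of $[0,1]$ is reached. Write $x=(\theta'-\theta)/h$. In both cases convexity gives
\[
(L-f)(\theta')\ge\tfrac\kappa2(x-1)^+\ge\tfrac\kappa4(x+|x|)-\tfrac\kappa2,\qquad\theta'\in[0,1].
\]
Take $\Lambda(\theta')=L(\theta')-\kappa x/4$. \qed

\section{What truncation hides}\label{sec:hidden}

From now on $\Fb$ is regularly varying with index $-\alpha$ and $2<\alpha<4$. We write $h=h_g$ and $\psi(m)=m^2\Fb(m)$, so $\psi\le E\omega^2$. The letters $c,C$ denote positive constants that depend only on the law of $\omega$ unless we say otherwise.

\subsection{The Flory scale.}
A weight of size $m$ pays for a detour of duration $m/\kappa$ that costs $\kappa$ per step. Such detours cover about $(m/\kappa)^2h(\theta,\kappa)$ sites. Asking that these sites hold about one weight of size $m$ leads to
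\[
\kappa^*(\theta,m)=\inf\{\kappa>0:\kappa^2\ge\psi(m)h(\theta,\kappa)\}.
\]
We also need to let neighboring levels contribute. Fix $0<\beta_0<(\alpha-2)/2$. Fix $\beta<1$ exceeding each of the numbers $(\alpha-2)/2$, $2(\alpha-2)/3$, $\alpha-2$ that is below $1$. With $k(x)=\min(x^\beta,x^{\beta_0})$, define for $M\ge1$
\[
\vp(\theta,M)=\sup_{m\ge1}k(m/M)\bigl(\kappa^*(\theta,m)+1/m\bigr),\qquad
\sigma_M(v)=\sqrt{M|v|\,\vp(\theta_v,M)},
\]
and $\sigma_M(0)=0$.

\subsubsection{Three examples.}
Suppose $\Fb(x)=x^{-\alpha}$ for large $x$, and let $\kappa\downarrow0$.
\begin{enumerate}
\item Inside a flat piece, $h\asymp1$ and $\kappa^*\asymp m^{-(\alpha-2)/2}$.
\item At a point of finite non-zero curvature, $h\asymp\sqrt\kappa$ and $\kappa^*\asymp m^{-2(\alpha-2)/3}$.
\item At a corner, $h\asymp\kappa$ and $\kappa^*\asymp m^{-(\alpha-2)}$.
\end{enumerate}
Weights of order one contribute $1/m$ to $g-g^{1/m}$. The big weights outweigh them when $\alpha<4$, $\alpha<7/2$ and $\alpha<3$ respectively, and this accounts for the ranges in our theorems.

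\subsection{Three estimates.}
The first estimate limits the contribution of the hidden weights.

\begin{thm}\label{thm:upper}
For all $\theta\in[0,1]$ and $M\ge1$, $g(\theta)-g^{1/M}(\theta)\le C\vp(\theta,M)$.
\end{thm}

The second says that truncated passage times stay close to their own shape function.

\begin{thm}\label{thm:rate}
For all $v\in\V\cap\Z^2$ and $M\ge1$,
\[
E\bigl|T^{1/M}(v)-g^{1/M}(v)\bigr|\le C\bigl(\sigma_M(v)+M\bigr).
\]
\end{thm}

The third says that the truncated shape cannot stay too close to a line lying above $g$.

\begin{thm}\label{thm:lower}
For each $B\ge1$ there is $c_B>0$ with the following property. Let $I\subset[0,1]$ be a closed interval, $M\ge1$ and $\Phi=\sqrt{\psi(M)|I|}$. If $\vp(\theta,M)\le B\Phi$ for all $\theta\in I$, then every affine $L\ge g$ satisfies
\[
\max_{\theta\in I}\bigl(L(\theta)-g^{1/M}(\theta)\bigr)\ge c_B\Phi.
\]
\end{thm}

\subsection{Proofs}
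\subsubsection{Preliminaries.}
We have $\sup_{m\ge1}k(m/M)/m=M^{-\beta}$. If $p\in\{1/2,2/3,1\}$ and $p(\alpha-2)<1$, Potter's bounds \cite[Theorem 1.5.6]{BGT} give
\begin{equation}\label{eq:potter}
\sup_{m\ge1}k(m/M)\psi(m)^p\le C\psi(M)^p,\qquad M^{-\beta}=o(\psi(M)^p).
\end{equation}
By Lemma \ref{lem:width}(i), for $\kappa>0$ and $a\ge1$,
\begin{equation}\label{eq:above}
\kappa\ge a\kappa^*(\theta,m)\quad\text{implies}\quad\kappa^2\ge a\psi(m)h(\theta,\kappa).
\end{equation}

\begin{lem}\label{lem:phi}
(i) The function $\vp=\vp(\theta,M)$ is continuous in $M$, and $M\vp$ is non-decreasing in $M$. Also $M^{-\beta}\le\vp\le C\sqrt{\psi(M)}$ and $h(\theta,\vp)\le\vp^2/\psi(M)$.

(ii) $\vp(\theta',M)\le C\bigl(\vp(\theta,M)+\sqrt{\psi(M)|\theta'-\theta|}\bigr)$.

(iii) If $h(\theta,\kappa)\to0$ as $\kappa\downarrow0$, then $\vp(\theta,M)=o(\sqrt{\psi(M)})$.

(iv) If $\alpha<3$, $\kappa>0$ and $\kappa^2\ge\psi(M)h(\theta,\kappa)$, then $\vp(\theta,M)\le C(\kappa+M^{-\beta})$.
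\end{lem}

\begin{proof}
Part (i) follows from the form of $k$, from $\kappa^*\le\sqrt\psi$, and from \eqref{eq:potter} and \eqref{eq:above}. By \eqref{eq:above} and Lemma \ref{lem:width}(ii),
\[
\kappa^*(\theta',m)\le2\kappa^*(\theta,m)+\sqrt{2\psi(m)|\theta'-\theta|},
\]
and \eqref{eq:potter} gives (ii). In (iii), $\kappa^*(\theta,m)^2\le\psi(m)h(\theta,\sqrt{\psi(m)})=o(\psi(m))$, and bounded values of $m$ contribute $O(M^{-\beta})$ to $\vp$. In (iv), put $a=\psi(m)/\psi(M)$. Lemma \ref{lem:width}(i) gives $\kappa^*(\theta,m)\le\kappa\max(a,\sqrt a)$, and we apply \eqref{eq:potter} with $p=1$ and $p=1/2$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:upper}.}
For $\theta\in\{0,1\}$ the left side is at most $E\omega^2/M$, so let $0<\theta<1$. Let $\Gamma_n$ be a geodesic for $T$ from $0$ to $v_n=(n,\lfloor n\theta\rfloor)$, with its first site omitted. For $m$ in $\mathcal M=\{M2^j:j\in\Z\}\cap[1,\infty)$, set
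\[
x(m)=\limsup_{n\to\infty}\frac mnE\#\{z\in\Gamma_n:\omega_z>m\},\quad
\rho(m)=\limsup_{n\to\infty}\frac1nE\sum_{z\in\Gamma_n}(\omega_z-\omega_z^{1/m}).
\]
Then $g(\theta)-g^{1/M}(\theta)\le\rho(M)$. Apply \eqref{eq:martin} to the weights $1_{[\omega>m]}$. It shows that the terms defining $x(m)$ are at most $C\sqrt{\psi(m)}$, which is summable over $\mathcal M$. So \eqref{eq:soft} and dominated convergence yield
\begin{equation}\label{eq:rho}
\rho(m)\le\frac4m+4\sum_{m'\in\mathcal M}\min(1,m'/m)\,x(m').
\end{equation}

{\sc Paths with $j$ big weights:} We claim that for each $R\ge1$ there is $C_R$ such that
\begin{equation}\label{eq:x}
Rx(m)\le\rho(m)+\kappa,\qquad\text{where }\kappa=C_R\bigl(\kappa^*(\theta,m)+1/m\bigr).
\end{equation}
Let $\tilde T$ be the passage time for the weights $\omega^{1/m}+Rm1_{[\omega>m]}$, and put $s=2/m$. If a path to $v_n$ meets weights above $m$ exactly at $z_1,\dots,z_j$, its new weight is at most
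\[
jRm+\sum_{i=1}^{j+1}T^{1/m}(z_{i-1},z_i),\qquad z_0=0,\ z_{j+1}=v_n.
\]
The terms of the sum depend on disjoint time intervals. Proposition \ref{prop:conc}(i) with $\lambda=0$ gives $Ee^{sT^{1/m}(u)}\le e^{sg(u)}$. The endpoint $u$ contributes at most $m$ to $T^{1/m}(u)$, so
\[
E\bigl[e^{sT^{1/m}(u)}1_{[\omega_u>m]}\bigr]\le e^2\Fb(m)e^{sg(u)}.
\]
Take $h=h(\theta,\kappa)$ and $\Lambda$ from Lemma \ref{lem:width}(iii) with $f=g$. Sum over $j$ and $z_1,\dots,z_j$ and use \eqref{eq:tent} to get
\[
Ee^{s\tilde T(v_n)}\le e^{s(\Lambda(v_n)+\kappa n)}\sum_{j\ge0}\bigl(e^{2R+2}\Fb(m)N\bigr)^j,
\]
where
\[
N=\sum_{t\ge1}\sum_{y\in\Z}\exp\Bigl(-\frac{\kappa t}m-\frac{\kappa|y-t\theta|}{2hm}\Bigr)\le\frac m\kappa\Bigl(2+\frac{4hm}\kappa\Bigr).
\]
By \eqref{eq:above}, $\Fb(m)N\le(2E\omega^2+4)/C_R$. For large $C_R$ the series is therefore at most $2$, and Jensen's inequality gives $\limsup_n E\tilde T(v_n)/n\le g(\theta)+\kappa$. Bounding $\tilde T(v_n)$ from below by the new weight of $\Gamma_n$ proves \eqref{eq:x}.

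{\sc Summing over levels:} Let $S=\sup_{m\in\mathcal M}k(m/M)x(m)$, which is finite by \eqref{eq:potter}. The ratio $k(m/M)/k(m'/M)$ is at most $(m/m')^\beta$ for $m'\le m$ and at most $(m/m')^{\beta_0}$ for $m'\ge m$. Since $\beta<1$ and $\beta_0>0$, \eqref{eq:rho} gives
\[
k(m/M)\rho(m)\le4\vp(\theta,M)+C_1S,
\]
with $C_1\ge1$ depending only on $\beta$ and $\beta_0$. Take $R=2C_1$ in \eqref{eq:x} to obtain $S\le C\vp(\theta,M)$. The last display with $m=M$ then gives $\rho(M)\le C\vp(\theta,M)$. \qed

\subsubsection{Proof of Theorem \ref{thm:rate}.}
Let $A_M(v)=g^{1/M}(v)-ET^{1/M}(v)\ge0$. It suffices to find a constant $K$ such that
\begin{equation}\label{eq:goal}
A_M(v)\le K\sigma_M(v)\qquad\text{for all $v$ and all }M\ge1.
\end{equation}
Indeed, Proposition \ref{prop:conc}(ii) and Theorem \ref{thm:upper} then give
\[
\operatorname{Var}T^{1/M}(v)\le M\bigl(g(v)-ET^{1/M}(v)\bigr)\le C\sigma_M(v)^2+KM\sigma_M(v).
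\]

We prove \eqref{eq:goal} by induction on $n=|v|$. Throughout, $K$ is large and $C$ does not depend on $K$. If $n\le K$, then $A_M(v)\le Cn\le K\sqrt n\le K\sigma_M(v)$. If $\theta=\theta_v$ is $0$ or $1$, then $A_M(v)=0$. So let $n>K$ and $0<\theta<1$, and assume \eqref{eq:goal} for all shorter vectors. We will show that
\begin{equation}\label{eq:step}
A_M(v)\le CK^{7/8}(\log K)\,\sigma_M(v)\qquad\text{whenever }n\vp(\theta,M)\ge M.
\end{equation}
This is enough. If $n\vp(\theta,M)<M$, Lemma \ref{lem:phi}(i) provides $M'\in[1,M]$ with $n\vp(\theta,M')=M'$. Then $\sigma_{M'}(v)=M'\le\sigma_M(v)$, and Theorem \ref{thm:upper} gives
\[
A_M(v)\le g(v)-ET^{1/M'}(v)\le C\sigma_{M'}(v)+A_{M'}(v).
\]
In both cases \eqref{eq:goal} follows for large $K$.

{\sc Scales:} Write $\lambda=1/M$, $\vp=\vp(\theta,M)$, $V=M\vp$ and $H=\vp^2/\psi(M)$. Set
\[
b=\lfloor n/K\rfloor,\quad r=\sqrt{bV},\quad s=1/r,\quad\kappa=r/b,\quad h=h_{g^\lambda}(\theta,\kappa),\quad\eta=K^{-3}.
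\]
Since $b\ge n/(2K)$ and $n\vp\ge M$, we have $\kappa\le\sqrt{2K}\vp$. Theorem \ref{thm:upper} gives $\Delta_g(\theta,\cdot)\le\Delta_{g^\lambda}(\theta,\cdot)+C\vp$. So Lemmas \ref{lem:width}(i) and \ref{lem:phi}(i) give
\begin{equation}\label{eq:hH}
h\le h_g(\theta,\kappa+C\vp)\le C\sqrt KH.
\end{equation}
By Lemma \ref{lem:phi}(ii), for $u=(t,y)\in\V$,
\begin{equation}\label{eq:sig}
\sigma_M(u)^2\le CV\bigl(t+\sqrt{t|y-t\theta|/H}\bigr).
\end{equation}
Take $\Lambda$ from Lemma \ref{lem:width}(iii) with $f=g^\lambda$, and put $e(u)=\Lambda(u)-ET^\lambda(u)$.

{\sc Joining a window to a point:} If $\lfloor\eta b\rfloor h\ge1$, let $b'=\lfloor\eta b\rfloor$ and $W=\lfloor b'h\rfloor$. Otherwise let $b'=0$ and $W=1$. In both cases $W\ge\eta bh/4$. For integers $0\le x<W$, the vectors $u=(b',\lfloor b'\theta\rfloor\pm x)$ are zero or have $|\theta_u-\theta|\le h$. For such $u$, \eqref{eq:hH} and \eqref{eq:sig} give $\sigma_M(u)^2\le C\eta K^{1/4}r^2$. By \eqref{eq:flat} and the induction hypothesis,
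\begin{equation}\label{eq:join}
e(u)\le2\kappa b'+K\sigma_M(u)\le Cr.
\end{equation}
For $a\in W\Z$ define
\[
Y_a^\lambda=\max_{0\le x,x'<W}\bigl[T^\lambda\bigl((0,x),(b,a+x')\bigr)-\Lambda(b,a+x'-x)\bigr].
\]
The maximum is over pairs joined by a path, and we keep only the finitely many $a$ for which there is such a pair. Let $\tilde b=b+2b'$ and $v_a=(\tilde b,a+2\lfloor b'\theta\rfloor)$.

Extend the optimal path backward to $(-b',-\lfloor b'\theta\rfloor)$ and forward to $(b+b',a+\lfloor b'\theta\rfloor)$, using geodesics for $T^\lambda$. The optimal pair $(x,x')$ depends only on the weights at times $1,\dots,b$, and the two extensions use other times. Taking expectations and using \eqref{eq:join} gives $-e(v_a)\ge EY_a^\lambda-Cr$.

Put $d_a=a+2\lfloor b'\theta\rfloor-\tilde b\theta$ and $\tilde e(a)=e(v_a)+\kappa\tilde b/2$. Proposition \ref{prop:conc}(i) and \eqref{eq:tent} yield
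\begin{equation}\label{eq:Y}
E\exp\bigl(sY_a^{\lambda+s/2}\bigr)\le Ce^{-s\tilde e(a)},\qquad\tilde e(a)\ge\frac{\kappa|d_a|}{4h}.
\end{equation}
Since $s\kappa=1/b$, it follows that
\begin{equation}\label{eq:entropy}
\sum_ae^{-s\tilde e(a)/2}\le2+16bh/W\le C/\eta.
\end{equation}

{\sc Two efficient vectors:} Let $\theta^*=\theta+2\{b'\theta\}/b$, where $\{\cdot\}$ is the fractional part. This number is rational and $|\theta^*-\theta|\le2\eta h$. By \eqref{eq:hH} and Lemma \ref{lem:phi}(ii), $\vp(\theta^*,M)\le C\vp$. Hence \eqref{eq:convex}, Theorem \ref{thm:upper} and \eqref{eq:flat} give
\begin{equation}\label{eq:long}
b\,g^{\lambda+s/2}(\theta^*)\ge b\Lambda(\theta^*)-2\kappa b-CsbV\ge b\Lambda(\theta^*)-Cr.
\end{equation}
Take a large $N$ with $Nb\theta^*\in W\Z$, and let $U=N(b,b\theta^*)$. At each time $ib$, a path from $0$ to $U$ lies in a window $[x_i,x_i+W)$ with $x_i\in W\Z$. By the choice of $\theta^*$, the increments $a_i=x_i-x_{i-1}$ satisfy $\sum_{i\le N}v_{a_i}=N\tilde b(1,\theta)$. Therefore $\sum_i\tilde e(a_i)\ge N\Psi$, where
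\[
\Psi=\min\Bigl\{\sum_a\pi_a\tilde e(a):\pi_a\ge0,\ \sum_a\pi_av_a=\tilde b(1,\theta)\Bigr\}.
\]
The $N$ blocks are independent. Sum over the sequences $(a_i)$ and use Jensen's inequality, \eqref{eq:Y} and \eqref{eq:entropy} to get
\[
\exp\bigl(s[ET^{\lambda+s/2}(U)-\Lambda(U)]\bigr)\le e^{-sN\Psi/2}(C/\eta)^N.
\]
Let $N\to\infty$. Comparison with \eqref{eq:long} gives $\Psi\le Cr\log K$.

The linear program defining $\Psi$ has two equality constraints, so it has a minimizer supported on at most two points. Since $n/\tilde b\le2K$, there are $a,a'$ and $p,p'\ge0$ with
\begin{equation}\label{eq:two}
v=pv_a+p'v_{a'},\qquad p\tilde e(a)+p'\tilde e(a')\le CKr\log K.
\end{equation}

{\sc The remainder:} The vector $v'=\{p\}v_a+\{p'\}v_{a'}=(t',y')$ lies in $\V\cap\Z^2$, and $t'\le4b<n$. By \eqref{eq:Y} and \eqref{eq:two}, $|y'-t'\theta|\le CKbh\log K$. So \eqref{eq:hH} and \eqref{eq:sig} give
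\[
\sigma_M(v')^2\le CK^{3/4}(\log K)^{1/2}r^2.
\]
Concavity of $g^\lambda$ gives $g^\lambda(v')\ge\{p\}ET^\lambda(v_a)+\{p'\}ET^\lambda(v_{a'})$. Together with superadditivity this yields
\[
ET^\lambda(v)\ge pET^\lambda(v_a)+p'ET^\lambda(v_{a'})-A_M(v').
\]
As $\Lambda(v)=g^\lambda(v)$, \eqref{eq:two} and the induction hypothesis give
\[
A_M(v)\le CKr\log K+K\sigma_M(v')\le CK^{11/8}r\log K.
\]
Finally $r\le\sigma_M(v)/\sqrt K$, which proves \eqref{eq:step}. \qed

\subsubsection{One big weight.}
For an affine $L\ge g$ and $M\ge1$, put
\[
Q_M(u)=L(u)-g^{1/M}(u)+\sigma_M(u)+M.
\]

\begin{lem}\label{lem:one}
Let $v\in\V\cap\Z^2$. Let $\mathcal S$ be a non-empty set of sites $z$ such that $z,v-z\in\V\setminus\{0\}$ and $Q_M(z)+Q_M(v-z)\le Q$. There is a constant $C_2$ for which the following hold.

(i) $E|T(v)-L(v)|\le C_2Q$.

(ii) For $x\ge C_2Q$,
\[
P\bigl[T(v)>L(v)+x/2,\text{ every geodesic visits }\mathcal S\bigr]\ge\tfrac14\min\bigl(|\mathcal S|\Fb(x),\tfrac12\bigr).
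\]

(iii) $|\mathcal S|\Fb(17C_2Q)<1/2$.
\end{lem}

\begin{proof}
For $z\in\mathcal S$ let $T_z=T(0,z)-\omega_z+T(z,v)$. Then $T_z\le T(v)$, and $T_z\ge T^{1/M}(0,z)-M+T^{1/M}(z,v)$. Theorem \ref{thm:rate} gives $E(L(v)-T_z)^+\le CQ$. Since $ET(v)\le L(v)$, part (i) follows.

Let $G_z$ be the event that $T_z\ge L(v)-x/4$ and that the passage time to $v$ with $\omega_z$ replaced by $0$ is at most $L(v)+x/2$. This event is independent of $\omega_z$. By Markov's inequality, $P[G_z]\ge3/4$ if $C_2$ is large. On $G_z\cap[\omega_z>x]$ we have $T(v)>L(v)+3x/4$, and every geodesic visits $z$.

Choose a subset of $\mathcal S$ that is as large as possible subject to its expected number $u$ of weights above $x$ being at most $1$. Then $u\ge\min(|\mathcal S|\Fb(x),1/2)$. The second order Bonferroni inequality bounds the probability in (ii) from below by $3u/4-u^2/2\ge u/4$.

For $x=17C_2Q$, part (i) bounds the same probability from above by $2/17<1/8$. This gives (iii).
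\end{proof}

\subsubsection{Proof of Theorem \ref{thm:lower}.}
Suppose that $L-g^{1/M}\le\Phi/\sqrt R$ on $I=[\theta-h,\theta+h]$. We show that this is impossible if $R$ is large in terms of $B$. Let $n=\lceil RM/\Phi\rceil$. Since $M/\Phi\ge1$, we have $n\le2RM/\Phi$. Since $B\Phi\ge\vp(\theta,M)\ge1/M$, we also have
\[
nh\ge\frac{RM\Phi}{2\psi(M)}\ge\frac{R}{2BE\omega^2}\ge2.
\]
Take $v=(3n,\lfloor3n\theta\rfloor)$ and
\[
\mathcal S=\{(t,y)\in\Z^2:n\le t\le2n,\ |y-t\theta|\le nh/2\}.
\]
Then $|\mathcal S|\ge n^2h/2\ge R^2/(4\Fb(M))$. For $z\in\mathcal S$, both $z$ and $v-z$ have length at most $2n$ and direction in $I$. So each has
\[
Q_M\le2n\Phi/\sqrt R+\sqrt{2MnB\Phi}+M\le7\sqrt{BR}\,M.
\]
Lemma \ref{lem:one}(iii) now gives $R^2\,\Fb(C\sqrt{BR}\,M)/\Fb(M)\le2$. Fix $\alpha'\in(\alpha,4)$. By Potter's bounds, the left side is at least $cB^{-\alpha'/2}R^{2-\alpha'/2}$ for all $M\ge1$. This is a contradiction for large $R$. \qed

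\section{The limit shape}\label{sec:shape}

Theorem \ref{thm:upper} says that truncation removes little of $g$ where the width is small. The function $L-g^{1/M}$ is convex, so its values at the ends of an interval control it inside. Theorem \ref{thm:lower} then restricts the possible shapes.

\begin{thm}\label{thm:concave}
If $2<\alpha<4$, then $g$ is strictly concave on $[0,1]$.
\end{thm}

\begin{thm}\label{thm:smooth}
If $2<\alpha<3$, then $g$ is continuously differentiable on $(0,1)$. Moreover, $\mu$ is locally doubling: for each compact $D\subset(0,1)$ there is $C_D$ such that $\mu(2J)\le C_D\mu(J)$ for all sufficiently short intervals $J\subset D$. Here $2J$ is the concentric interval of twice the length.
\end{thm}

{\bf Remark}: Neither theorem requires $\omega$ to have a continuous distribution. Regular variation of the tail is the only assumption on the non-negative weights.

\subsection{Proofs}
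\subsubsection{Proof of Theorem \ref{thm:concave}.}
Suppose $g$ agrees with an affine function $L$ on a maximal interval $I=[\theta_1,\theta_2]$ with $\theta_1<\theta_2$. By concavity, $L\ge g$. If $\theta_i\in(0,1)$, maximality gives $\Delta_g(\theta_i,h)>0$ for all $h>0$, so $h(\theta_i,\kappa)\to0$ as $\kappa\downarrow0$. If $\theta_i\in\{0,1\}$, the width is $0$.

By Theorem \ref{thm:upper} and Lemma \ref{lem:phi}(iii), $L-g^{1/M}=o(\sqrt{\psi(M)})$ at $\theta_1$ and $\theta_2$ as $M\to\infty$. By convexity the same holds uniformly on $I$. But by Lemma \ref{lem:phi}(i), Theorem \ref{thm:lower} applies with $B=1+C/\sqrt{|I|}$. It gives $\max_I(L-g^{1/M})\ge c_B\sqrt{\psi(M)|I|}$ for all $M$, a contradiction. \qed

\subsubsection{Proof of Theorem \ref{thm:smooth}.}
Fix $\tau\in(0,1/2)$. We find $\epsilon,r_0>0$ such that for $\theta\in[\tau,1-\tau]$ and $0<r\le r_0$,
\begin{equation}\label{eq:balance}
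\mu\bigl((\theta,\theta+r)\bigr)\ge\epsilon\,\mu\bigl([\theta-\epsilon r,\theta+\epsilon r]\bigr).
\end{equation}
Constants may depend on $\tau$ but not on $\epsilon$, $r$ or $\theta$. Let $\epsilon<1/4$ and $r_0\le\tau/2$, and suppose \eqref{eq:balance} fails. Put $q=\mu([\theta-\epsilon r,\theta+\epsilon r])$. Then $0<q\le C$. If $r_0$ is small, regular variation provides $M\ge1$ with
\[
\epsilon rq^2/4\le\psi(M)\le\epsilon rq^2/2.
\]
Let $\kappa=\epsilon rq$. For $h>2\epsilon r$ we have $\Delta_g(\theta,h)\ge(h-\epsilon r)q>\kappa$. Hence $h(\theta,\kappa)\le2\epsilon r$ and $\kappa^2\ge\psi(M)h(\theta,\kappa)$. Also $M^{-\beta}\le C\psi(M)\le C\kappa$ by \eqref{eq:potter}. Parts (iv) and (ii) of Lemma \ref{lem:phi} give
\begin{equation}\label{eq:near}
\vp(\theta+x,M)\le Cq\bigl(\epsilon r+\sqrt{\epsilon rx}\bigr),\qquad0\le x\le r.
\end{equation}

Let $I=[\theta,\theta+\sqrt\epsilon\,r]$. Then $\Phi=\sqrt{\psi(M)|I|}\asymp\epsilon^{3/4}rq$. By \eqref{eq:near}, $\vp(\cdot,M)\le B\Phi$ on $I$, with $B$ independent of $\epsilon$.

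Let $L$ be the supporting line of $g$ at $\theta$ whose slope is the right derivative. Since \eqref{eq:balance} fails, $(L-g)(\theta+r)\le\epsilon rq$. Theorem \ref{thm:upper} and \eqref{eq:near} then give
\[
(L-g^{1/M})(\theta)\le C\epsilon rq,\qquad(L-g^{1/M})(\theta+r)\le C\sqrt\epsilon\,rq.
\]
By convexity, $L-g^{1/M}\le C\epsilon rq\le C\epsilon^{1/4}\Phi$ on $I$. For small $\epsilon$ this contradicts Theorem \ref{thm:lower}, so \eqref{eq:balance} holds.

Letting $r\downarrow0$ in \eqref{eq:balance} shows that $\mu$ has no atoms, so $g$ is continuously differentiable. By symmetry, \eqref{eq:balance} also holds with $(\theta-r,\theta)$ on the left. Hence enlarging a short interval by the factor $1+2\epsilon$ multiplies its mass by at most $1+2/\epsilon$. A bounded number of such enlargements gives the doubling property. \qed

\section{Finding the fluctuation exponents}\label{sec:exp}

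In this section $2<\alpha<7/2$. Choose $a_n\to\infty$ with
\[
n^{3/2}a_n^{1/2}\Fb(a_n)\to1,\qquad\text{and set}\quad w_n=\sqrt{na_n},\quad\kappa_n=a_n/n.
\]
Then $a_n$ and $w_n$ are regularly varying with the indices $\chi$ and $\xi$ in \eqref{eq:flory}, and $\psi(a_n)\sim\kappa_n^{3/2}$.

\begin{dfn}
A sequence of lattice points $v_n=(n,n\theta_n)$ with $\theta_n\to\theta\in(0,1)$ is \emph{regular} if there are $c,C>0$ such that for all large $n$,
\[
h(\theta_n,\kappa_n)\ge c\sqrt{\kappa_n}\qquad\text{and}\qquad h(\theta_n,\kappa)\le C\sqrt\kappa\quad\text{for all }\kappa\ge\kappa_n.
\]
\end{dfn}

If $\Delta_g(\theta,h)\asymp h^2$ as $h\downarrow0$, then $(n,\lfloor n\theta\rfloor)$ is regular by Lemma \ref{lem:width}(ii). This covers every $\theta$ at which $g''(\theta)$ exists and is non-zero. Regular sequences exist without any such assumption.

\begin{prop}\label{prop:exist}
The limits $\theta$ of regular sequences are dense in $(0,1)$. If $2<\alpha<3$, the directions $\theta$ for which $(n,\lfloor n\theta\rfloor)$ is regular are dense in $(0,1)$.
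\end{prop}

Choose any geodesic from $0$ to $v_n$, and let $\Xi_n$ be the maximum of $|y-t\theta_n|$ over its sites $(t,y)$.

\begin{thm}\label{thm:exp}
Let $2<\alpha<7/2$ and let $v_n$ be regular. There are $c,C>0$, depending on the sequence, such that for all large $n$ and all $x>0$,
\begin{equation}\label{eq:up}
E|T(v_n)-g(v_n)|\le Ca_n,\qquad P[\Xi_n>xw_n]\le C/x.
\end{equation}
Moreover, for every $x>0$,
\begin{equation}\label{eq:low}
\liminf_{n\to\infty}P\bigl[T(v_n)>g(v_n)+xa_n,\ \Xi_n\ge cw_n\bigr]>0.
\end{equation}
In particular, $E|T(v_n)-ET(v_n)|\asymp a_n$. The sequence $(T(v_n)-g(v_n))/a_n$ is tight and has no degenerate subsequential limit. The sequence $\Xi_n/w_n$ is tight and has no subsequential limit concentrated at $0$.
\end{thm}

\begin{proof}
Write $\kappa=\kappa_n$, $M=a_n$ and $h=h(\theta_n,\kappa)$, so that $h\asymp\sqrt\kappa=w_n/n$. Regularity gives $h(\theta_n,\kappa')\le C\sqrt{\kappa'\vee\kappa}$ for all $\kappa'>0$. Therefore
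\[
\kappa^*(\theta_n,m)\le C\bigl(\psi(m)^{2/3}+\psi(m)^{1/2}\kappa^{1/4}\bigr).
\]
Apply \eqref{eq:potter} with $p=2/3$ and $p=1/2$, and then Lemma \ref{lem:phi}(ii). This gives $\vp(\theta',M)\le C\kappa$ for $|\theta'-\theta_n|\le h$. Let $L$ be a supporting line of $g$ at $\theta_n$. Then $L-g\le\kappa$ on the same interval, and Theorem \ref{thm:upper} yields
\begin{equation}\label{eq:cheap}
Q_M(u)\le Ca_n\qquad\text{if }|u|\le n\text{ and }|\theta_u-\theta_n|\le h.
\end{equation}
Apply Lemma \ref{lem:one} to $v_n$ with
\[
\mathcal S=\{(t,y)\in\Z^2:n/3\le t\le2n/3,\ nh/6<y-t\theta_n\le nh/3\}.
\]
By \eqref{eq:cheap} we may take $Q=Ca_n$. Part (i) of the lemma gives the first bound in \eqref{eq:up}. Since $|\mathcal S|\ge cnw_n$ and $nw_n\Fb(a_n)\to1$, we have $\liminf_n|\mathcal S|\Fb(xa_n)>0$ for every $x$. Part (ii) then gives \eqref{eq:low}. The second bound in \eqref{eq:up} is proved in Section \ref{sec:trans}.

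For the last assertions, note that $T(v_n)\le g(v_n)+2Ca_n$ with probability at least $1/2$. On the other hand, $T(v_n)>g(v_n)+4Ca_n$ with probability bounded away from $0$.
\end{proof}

{\bf Remark}: We do not prove \eqref{eq:flory} for $7/2\le\alpha<5$, where $\chi\le1/2$ and variance bounds no longer control the small weights. In a prescribed direction, such as the diagonal, Theorem \ref{thm:exp} still needs the curvature condition. We also leave open the limit law of the fluctuations.

\subsection{Details}
\subsubsection{The transversal upper bound.}\label{sec:trans}
Keep the notation of the proof above. Take $\Lambda$ from Lemma \ref{lem:width}(iii) for $g$, $\theta_n$ and $\kappa$, and define
\[
G_t^\pm=\max_{0\le y\le t}\Bigl[T\bigl(0,(t,y)\bigr)-\Lambda(t,y)\pm\frac\kappa{4h}(y-t\theta_n)\Bigr].
\]
Let $\mathcal F_t$ be generated by the weights up to time $t$. Restarting from the maximizer at time $t$ shows that
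\begin{equation}\label{eq:super}
E[G^\pm_{t+t'}\mid\mathcal F_t]\ge G^\pm_t+EG^\pm_{t'}.
\end{equation}
So $EG_t^\pm$ is superadditive in $t$, and \eqref{eq:martin} and \eqref{eq:tent} give $EG^\pm_t\le\kappa t/2$.

Next, $E(G_t^\pm)^-\le Ca_n$ for all $t\le n$. For $t\ge1/h$, take $y=\lfloor t\theta_n\rfloor$ and use \eqref{eq:flat}, \eqref{eq:cheap} and Theorem \ref{thm:rate}. For $t<1/h$, we have $G_t^\pm\ge-Ct$, because $\kappa/h$ and the coefficients of $\Lambda$ are bounded. This suffices since $1/h\asymp\sqrt{n/a_n}=o(a_n)$.

Thus $E|G_n^\pm|\le Ca_n$, and \eqref{eq:super} gives $G_t^\pm\le E[G_n^\pm\mid\mathcal F_t]+Ca_n$ for $t\le n$. By Doob's maximal inequality, $G^*=\max_{t\le n}\max(G_t^+,G_t^-)$ satisfies $P[G^*>xa_n]\le C/x$.

Let $G^{**}$ be the same quantity for the weights reflected by $z\mapsto v_n-z$. It has the same distribution as $G^*$. Splitting the geodesic at any of its sites $(t,y)$ gives
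\[
T(v_n)-g(v_n)\le G^*-\frac\kappa{4h}|y-t\theta_n|+G^{**}+\omega_{v_n}.
\]
Hence $\Xi_n\le(4h/\kappa)\bigl(G^*+G^{**}+\omega_{v_n}+|T(v_n)-g(v_n)|\bigr)$. Since $ha_n/\kappa\asymp w_n$, the second bound in \eqref{eq:up} follows. \qed

\subsubsection{Proof of Proposition \ref{prop:exist}.}
Let $J_0\subset(0,1)$ be a non-degenerate closed interval. By Theorem \ref{thm:concave}, $d=\mu(J_0)/|J_0|>0$. We construct nested closed intervals $J_j$ with $|J_j|=2^{-j}|J_0|$ and
\begin{equation}\label{eq:nest}
\mu(J_j^\circ)\le d|J_j|\le\mu(J_j).
\end{equation}
Given $J_j$, slide a closed interval $J$ of half its length across it. The positions with $\mu(J)\ge d|J|$ form a closed set, and so do those with $\mu(J^\circ)\le d|J|$. These two sets cover all positions. By \eqref{eq:nest}, each contains one of the two halves of $J_j$. By connectedness they intersect, and a common point gives $J_{j+1}$.

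Let $\theta$ be the point common to all $J_j$. For large $j$, $\Delta_g(\theta,2|J_j|)\ge d|J_j|^2$. Hence $h(\theta,\kappa)\le C\sqrt\kappa$ for all $\kappa>0$.

Given $n$, choose $j$ with $|J_j|\asymp\sqrt{\kappa_n}$, and let $\theta_n$ be a multiple of $1/n$ nearest to the midpoint of $J_j$. Lemma \ref{lem:width}(ii) gives $h(\theta_n,\kappa)\le C\sqrt\kappa$ for $\kappa\ge\kappa_n$. For large $n$ and $h\le|J_j|/3$, we have $\Delta_g(\theta_n,h)\le h\mu(J_j^\circ)\le hd|J_j|$. So $h(\theta_n,\kappa_n)\ge c\sqrt{\kappa_n}$, and $(n,n\theta_n)$ is regular with limit $\theta\in J_0$.

If $\alpha<3$, Theorem \ref{thm:smooth} and \eqref{eq:nest} give $\mu([\theta-h,\theta+h])\le Ch$ for small $h$. Then $\Delta_g(\theta,h)\asymp h^2$, and $(n,\lfloor n\theta\rfloor)$ is regular. \qed

\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.}, 130:489--528, 1990.
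\bibitem{Alexander} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.}, 25:30--55, 1997.
\bibitem{AD} A. Auffinger and M. Damron. Differentiability at the edge of the percolation cone and related results in first-passage percolation. \emph{Probab. Theory Related Fields}, 156:193--227, 2013.
\bibitem{ADH} A. Auffinger, M. Damron, and J. Hanson. \emph{50 Years of First-Passage Percolation}. American Mathematical Society, 2017.
\bibitem{AL} A. Auffinger and O. Louidor. Directed polymers in a random environment with heavy tails. \emph{Comm. Pure Appl. Math.}, 64:183--204, 2011.
\bibitem{BD} Y. Bakhtin and D. Dow. Differentiability of the shape function for directed polymers in continuous space. Preprint, 2023.
\bibitem{BT} Q. Berger and N. Torri. Directed polymers in heavy-tail random environment. \emph{Ann. Probab.}, 47:4024--4076, 2019.
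\bibitem{BGT} N. H. Bingham, C. M. Goldie, and J. L. Teugels. \emph{Regular Variation}. Cambridge University Press, 1987.
\bibitem{BBP} G. Biroli, J.-P. Bouchaud, and M. Potters. Extreme value problems in random matrix theory and other disordered systems. \emph{J. Stat. Mech.}, P07019, 2007.
\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{DH} M. Damron and M. Hochman. Examples of nonpolygonal limit shapes in i.i.d.\ first-passage percolation and infinite coexistence in spatial growth models. \emph{Ann. Appl. Probab.}, 23:1074--1085, 2013.
\bibitem{DZ} P. S. Dey and N. Zygouras. High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder. \emph{Ann. Probab.}, 44:4006--4048, 2016.
\bibitem{DL} R. Durrett and T. M. Liggett. The shape of the limit set in Richardson's growth model. \emph{Ann. Probab.}, 9:186--193, 1981.
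\bibitem{GGN} S. Ganguly, V. Ginsburg, and K. Nam. Last passage percolation in hierarchical environments. Preprint, 2024.
\bibitem{GRS} N. Georgiou, F. Rassoul-Agha, and T. Sepp\"al\"ainen. Stationary cocycles and Busemann functions for the corner growth model. \emph{Probab. Theory Related Fields}, 169:177--222, 2017.
\bibitem{GLBR} T. Gueudr\'e, P. Le Doussal, J.-P. Bouchaud, and A. Rosso. Ground-state statistics of directed polymers with heavy-tailed disorder. \emph{Phys. Rev. E}, 91:062110, 2015.
\bibitem{HM} B. Hambly and J. B. Martin. Heavy tails in last-passage percolation. \emph{Probab. Theory Related Fields}, 137:227--275, 2007.
\bibitem{Johansson} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.}, 209:437--476, 2000.
\bibitem{Krug} J. Krug. Kinetic roughening by exceptional fluctuations. \emph{J. Physique I}, 1:9--12, 1991.
\bibitem{LRR} F. Lindskog, S. I. Resnick, and J. Roy. Regularly varying measures on metric spaces: hidden regular variation and hidden jumps. \emph{Probab. Surv.}, 11:270--314, 2014.
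\bibitem{Martin} J. B. Martin. Limiting shape for directed percolation models. \emph{Ann. Probab.}, 32:2908--2937, 2004.
\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.}, 23:977--1005, 1995.
\bibitem{Rost} H. Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete}, 58:41--53, 1981.
\bibitem{Zhang} Y.-C. Zhang. Growth anomaly and its implications. \emph{Physica A}, 170:1--13, 1990.
\end{thebibliography}

\end{document}
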